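\documentclass[a4paper,10pt]{amsart}

\usepackage{amsmath,amsthm,amssymb,amsfonts}
\usepackage{enumitem}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dens}{dens}
\DeclareMathOperator{\dist}{dist}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\abs}[1]{\left|{#1}\right|}
\newcommand{\norm}[1]{\left\|{#1}\right\|}
\newcommand{\lipfree}[1]{\mathcal{F}({#1})}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[The Lipschitz structure of $\ell_\infty$]{The Lipschitz structure of $\ell_\infty$ and the Lipschitz classification of $L_\infty$ spaces}
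\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $\ell_\infty$ is not determined by its Lipschitz structure: it is Lipschitz isomorphic to $L_\infty(\{-1,1\}^{\cc})$, a space that admits no injective bounded operator into $\ell_\infty$. More generally, two infinite-dimensional $L_\infty$ spaces over $\sigma$-finite measures are Lipschitz isomorphic if and only if they have the same density character. We characterise the dual spaces that are Lipschitz isomorphic to $\ell_\infty$, and show that no dual space containing $c_0$ is determined by its Lipschitz structure. As an application, every Banach space of density at most $\cc$, and in particular $c_0$, is a Lipschitz quotient of $\ell_\infty$.
\end{abstract}

\maketitle

\section{Introduction}

Two metric spaces are \emph{Lipschitz isomorphic} if there is a Lipschitz bijection between them with Lipschitz inverse. A Banach space is \emph{determined by its Lipschitz structure} if it is linearly isomorphic to every Banach space that is Lipschitz isomorphic to it. For a metric space $M$ with a base point, let $\Lip(M)$ be the space of real Lipschitz functions on $M$ that vanish at that point, normed by the Lipschitz constant. The evaluations $\delta(x)$, $x\in M$, generate a predual $\lipfree{M}$ of $\Lip(M)$, the \emph{Lipschitz-free space} over $M$. Its elements $m_{x,y}=(\delta(x)-\delta(y))/d(x,y)$ are called \emph{molecules}. Every Lipschitz map from $M$ into a Banach space that vanishes at the base point extends to a bounded operator on $\lipfree{M}$. In particular, the identity of a Banach space $X$ extends to the \emph{barycentre map} $\beta:\lipfree{X}\to X$.

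One of the main motivations for the study of these spaces is the problem of deciding which Banach spaces are determined by their Lipschitz structure; see \cite{BL,GK,GLZ,Kalton08}. The spaces $\ell_p$ and $L_p$ have this property for $1<p<\infty$ \cite{HM}, and so does $c_0$ \cite{GKL}. Aharoni and Lindenstrauss \cite{AhL} showed that $c_0(\Gamma)$ fails it when $\Gamma$ has the cardinality $\cc$ of the continuum, and Godefroy and Kalton \cite{GK} obtained many more nonseparable counterexamples from the barycentre map. Separable counterexamples have appeared in the recent preprints \cite{OAI,Tanaka}; these are spaces constructed for the purpose. The case of $\ell_1$ is unsolved, see \cite{CK}. To the best of our knowledge, so was the case of $\ell_\infty$, or equivalently of $L_\infty[0,1]=\Lip([0,1])$.

In this paper we settle the case of $\ell_\infty$. Our starting point is the theorem of Aliaga and Rueda Zoca \cite{AR} that describes when a sequence of molecules is normed by a single Lipschitz function. In an $L_\infty$ space their condition asks that certain sets intersect pairwise, whereas a linear norming functional requires all finite intersections to be non-null. Dow and Stepr\=ans \cite{DS} discovered that these two requirements are very different in large measure algebras. In Section \ref{sec:lifting} we turn this difference into an explicit nonlinear isometry from a large $L_\infty$ space into a smaller one, which has a linear left inverse (Theorem \ref{th:lifting}).

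Section \ref{sec:class} contains the main results. We show that $\ell_\infty$ is Lipschitz isomorphic, but not linearly isomorphic, to $L_\infty(\{-1,1\}^{\cc})$ (Theorem \ref{th:main}). Both spaces are classical, dual and injective. We then obtain the complete Lipschitz classification of the infinite-dimensional spaces $L_\infty(\mu)$ for $\sigma$-finite $\mu$: the only invariant is the density character (Theorem \ref{th:class}). Their linear classification, due to Rosenthal \cite{Ros1}, is strictly finer. We also prove that an infinite-dimensional space complemented in its bidual is Lipschitz isomorphic to $\ell_\infty$ exactly when it is injective and bi-Lipschitz embeddable into $\ell_\infty$ (Theorem \ref{th:injective}). In addition, no dual space containing $c_0$ is determined by its Lipschitz structure. This covers $\Lip(M)$ for every infinite $M$ (Corollary \ref{cor:dual}).

Section \ref{sec:remarks} gives two applications. The Lipschitz quotients of $\ell_\infty$ are all the Banach spaces of density at most $\cc$ (Theorem \ref{th:quotient}), and every weakly compactly generated space of density at most $\cc$ admits a bi-Lipschitz embedding into $\ell_\infty$ (Theorem \ref{th:wcg}).

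\textbf{Notation:}
All Banach spaces are real. We write $X\simeq Y$ for linear isomorphism, $X\sim Y$ for Lipschitz isomorphism, $\dens X$ for the density character, and $\ell_\infty(X)$ for the space of bounded sequences in $X$. Given a set or a cardinal $\Gamma$, we let $\mu_\Gamma$ be the uniform product probability on $\{-1,1\}^\Gamma$ and $r_\gamma$, $\gamma\in\Gamma$, the coordinate functions. For $G\subset\Gamma$, $\EE_G$ is the conditional expectation with respect to the coordinates in $G$. Each element of $L_1(\mu_\Gamma)$ depends on countably many coordinates, and those that depend on finitely many are dense.

A Banach space is \emph{injective} if it is complemented in every Banach space that contains it; equivalently, bounded operators into it can always be extended to larger domains. We will use the following classical facts.
\begin{enumerate}[label={(F\arabic*)}]
\item\label{F1} If $\mu$ is $\sigma$-finite then every bounded subset of $L_\infty(\mu)$ has a lattice supremum and infimum, and operators into $L_\infty(\mu)$ extend with the same norm. The same holds for $C(K)$ if $K$ is compact and extremally disconnected \cite[Section 4.3]{AK}.
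\item\label{F2} If $\mu,\nu$ are $\sigma$-finite and $L_\infty(\mu)$, $L_\infty(\nu)$ are infinite-dimensional, then $L_\infty(\mu)\simeq L_\infty(\nu)$ if and only if $\dens L_1(\mu)=\dens L_1(\nu)$ \cite{Ros1}.
\item\label{F3} Every infinite-dimensional injective space contains a copy of $\ell_\infty$ \cite{Ros2}.
\item\label{F4} If a closed subspace $X$ of a Banach space $W$ is a Lipschitz retract of $W$ and is complemented in $X^{**}$, then it is complemented in $W$. This is due to Lindenstrauss, see \cite[Chapter 7]{BL}.
\end{enumerate}

\section{An isometric lifting for $L_\infty$ spaces}\label{sec:lifting}

The purpose of this section is to build a small family of Lipschitz functions on $L_\infty(\mu_\Gamma)$ that can do the job of the point evaluations. The next example explains why Lipschitz functions may succeed where linear functionals do not.

\begin{example}\label{ex:linked}
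By \cite[Theorem 2.4]{AR}, there is a $1$-Lipschitz function taking the value $1$ at all the molecules $m_{x_n,y_n}$ if and only if the pairs $(x_n,y_n)$ are \emph{cyclically monotone}, that is,
$$
d(x_{i_1},y_{i_1})+\ldots+d(x_{i_m},y_{i_m})\leq d(x_{i_1},y_{i_2})+\ldots+d(x_{i_m},y_{i_1})
$$
for all $i_1,\ldots,i_m$. In $L_\infty(\mu)$, take $x_n=\chi_{A_n}$ and $y_n=-\chi_{A_n}$ for non-null sets $A_n$. The distance $\norm{x_i-y_j}$ is $2$ if $A_i\cap A_j$ is non-null and $1$ otherwise. So the condition says that the family $\{A_n\}$ is \emph{linked}: any two of its members have non-null intersection. On the other hand, a norm one linear functional with value $1$ at every $\chi_{A_n}$ is a finitely additive probability, and its existence forces all finite intersections to be non-null.
\end{example}

Dow and Stepr\=ans \cite{DS} proved that the non-null sets for $\mu_\cc$ form a countable union of linked families. The construction below is an analytic version of their idea, arranged so that it works for all cardinals.

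Fix a set $S$ with at least two elements, put $\Gamma=S^\NN$ and let $p_n:\Gamma\to S^n$ be the restriction to the first $n$ coordinates. Let $\nu_n$ be the uniform product probability on
$$\Omega_n=\{-1,0,1\}^{S^n}.$$
To a finite set $H\subset\Gamma$ and a point $\omega\in\Omega_n$ we associate the Riesz product
$$
R_{H,\omega}=\prod_{\gamma\in H}\bigl(1+\omega(p_n\gamma)\,r_\gamma\bigr)\in L_\infty(\mu_\Gamma).
$$
Since the $r_\gamma$ are independent signs with mean zero, we have
\begin{equation}\label{eq:riesz}
0\leq R_{H,\omega}\leq 2^{\abs{H}},\qquad \int R_{H,\omega}\,d\mu_\Gamma=1,\qquad \EE_G R_{H,\omega}=R_{H\cap G,\omega}.
\end{equation}
For $f\in L_\infty(\mu_\Gamma)$ set
$$(T_{n,H}f)(\omega)=\int fR_{H,\omega}\,d\mu_\Gamma .$$
This function depends on finitely many coordinates of $\omega$, and $T_{n,H}$ is a norm one operator from $L_\infty(\mu_\Gamma)$ to $L_\infty(\nu_n)$. Using \ref{F1}, define for $n,k\in\NN$
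\begin{equation}\label{eq:Phi}
\Phi_{n,k}(f)=\bigvee_{\substack{F\subset\Gamma\\ \abs{F}\leq k}}\ \bigwedge_{\substack{F'\subset\Gamma\\ \abs{F'}\leq k}} T_{n,F\cup F'}f\ \in L_\infty(\nu_n).
\end{equation}
The inequalities $T_{n,H}f\leq T_{n,H}g+\norm{f-g}$ pass to infima and suprema, so $\Phi_{n,k}$ is $1$-Lipschitz. It also vanishes at $0$. Hence $\Phi=(\Phi_{n,k})_{n,k}$ is a $1$-Lipschitz map from $L_\infty(\mu_\Gamma)$ into
$$
X_S=\Bigl(\bigoplus_{n,k\in\NN}L_\infty(\nu_n)\Bigr)_{\ell_\infty}.
$$
If $S$ is finite then every $\Omega_n$ is finite, and so $X_S=\ell_\infty$.

The following lemma is the heart of the matter. It says that a Riesz product can be concentrated on any given set in such a way that $k$ further factors, chosen arbitrarily, do not spoil the concentration.

\begin{lemma}\label{lm:concentration}
Let $A\subset\{-1,1\}^\Gamma$ have positive measure and let $\varepsilon>0$. There are $n,k\in\NN$, a set $F_0\subset\Gamma$ with $\abs{F_0}\leq k$ and a set $B\subset\Omega_n$ with $\nu_n(B)>0$ such that
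$$\int_A R_{H,\omega}\,d\mu_\Gamma\geq 1-\varepsilon$$
whenever $\omega\in B$, $F_0\subset H\subset\Gamma$ and $\abs{H}\leq 2k$.
\end{lemma}

\begin{proof}
The set $A$ can be approximated in measure by finite disjoint unions of cylinders. So there are a nonempty finite set $F_0\subset\Gamma$ and signs $s_\gamma$, $\gamma\in F_0$, such that the cylinder $C=\{r_\gamma=s_\gamma\text{ for all }\gamma\in F_0\}$ satisfies
$$\mu_\Gamma(A\cap C)\geq\Bigl(1-\frac{\varepsilon}{2}\Bigr)\mu_\Gamma(C).$$
Put $k=\abs{F_0}$. Next choose a finite set $G$ with $F_0\subset G\subset\Gamma$ and
$$\norm{\chi_A-\EE_G\chi_A}_1\leq 4^{-k}\frac{\varepsilon}{2},$$
and then choose $n$ such that $p_n$ is injective on $G$. Let $B$ consist of those $\omega\in\Omega_n$ for which
$$\omega(p_n\gamma)=s_\gamma\ \text{ for }\gamma\in F_0,\qquad \omega(p_n\gamma)=0\ \text{ for }\gamma\in G\setminus F_0 .$$
These conditions concern distinct coordinates, so $\nu_n(B)=3^{-\abs{G}}>0$.

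Let $\omega$ and $H$ be as in the statement. By \eqref{eq:riesz} and the definition of $B$,
$$\EE_GR_{H,\omega}=R_{H\cap G,\omega}=\prod_{\gamma\in F_0}(1+s_\gamma r_\gamma)=\frac{\chi_C}{\mu_\Gamma(C)} .$$
As $0\leq R_{H,\omega}\leq 4^k$, it follows that
\begin{align*}
\int_A R_{H,\omega}\,d\mu_\Gamma&\geq\int(\EE_G\chi_A)R_{H,\omega}\,d\mu_\Gamma-\frac{\varepsilon}{2}
=\int_A\EE_GR_{H,\omega}\,d\mu_\Gamma-\frac{\varepsilon}{2}\\
&=\frac{\mu_\Gamma(A\cap C)}{\mu_\Gamma(C)}-\frac{\varepsilon}{2}\geq 1-\varepsilon .\qedhere
\end{align*}
\end{proof}

We are ready for the main result of the section.

\begin{theorem}\label{th:lifting}
Let $S$ be a set with at least two elements and $\Gamma=S^\NN$. The map $\Phi:L_\infty(\mu_\Gamma)\to X_S$ preserves distances, and there is a norm one linear operator $Q:X_S\to L_\infty(\mu_\Gamma)$ such that $Q(\Phi(f))=f$ for every $f\in L_\infty(\mu_\Gamma)$.
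\end{theorem}

\begin{proof}
We claim that for all $f_1,\ldots,f_m\in L_\infty(\mu_\Gamma)$ and $a_1,\ldots,a_m\in\RR$,
\begin{equation}\label{eq:domination}
\Bigl\|\sum_{i=1}^m a_if_i\Bigr\|\leq\Bigl\|\sum_{i=1}^m a_i\Phi(f_i)\Bigr\| .
\end{equation}
Write $f=\sum_i a_if_i$, $a=\sum_i\abs{a_i}$ and $b=\max_i\norm{f_i}$, and fix $\varepsilon>0$. The set where $\abs{f}\geq\norm{f}-\varepsilon$ has positive measure. Splitting it into finitely many pieces, we find a subset $A$ of positive measure and numbers $c_i\in[-b,b]$ such that $\abs{f_i-c_i}\leq\varepsilon$ on $A$ for every $i$. In particular
\begin{equation}\label{eq:constants}
\Bigl|\sum_{i=1}^m a_ic_i\Bigr|\geq\norm{f}-(1+a)\varepsilon .
\end{equation}
Let $n,k,F_0,B$ be given by Lemma \ref{lm:concentration}, and put $\eta=(1+2b)\varepsilon$. If $F_0\subset H$, $\abs{H}\leq 2k$ and $\omega\in B$, then $R_{H,\omega}$ is a probability density with mass at most $\varepsilon$ outside $A$. Therefore
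\begin{equation}\label{eq:close}
\abs{(T_{n,H}f_i)(\omega)-c_i}\leq\int\abs{f_i-c_i}R_{H,\omega}\,d\mu_\Gamma\leq\eta .
\end{equation}
Taking $F=F_0$ in \eqref{eq:Phi} gives a lower bound for $\Phi_{n,k}$, and taking $F'=F_0$ gives an upper bound:
$$
\bigwedge_{\abs{F'}\leq k}T_{n,F_0\cup F'}f_i\ \leq\ \Phi_{n,k}(f_i)\ \leq\ \bigvee_{\abs{F}\leq k}T_{n,F\cup F_0}f_i .
$$
Estimate \eqref{eq:close} applies to every function on both sides, and restriction to $B$ preserves lattice suprema and infima. Hence $\abs{\Phi_{n,k}(f_i)-c_i}\leq\eta$ almost everywhere on $B$. Since $\nu_n(B)>0$, \eqref{eq:constants} yields
$$
\Bigl\|\sum_{i=1}^m a_i\Phi_{n,k}(f_i)\Bigr\|\geq\norm{f}-(1+a)\varepsilon-a\eta .
$$
As $\varepsilon$ was arbitrary, \eqref{eq:domination} follows.

By \eqref{eq:domination}, the rule $\sum_i a_i\Phi(f_i)\mapsto\sum_i a_if_i$ defines a linear operator of norm at most $1$ on the linear span of the range of $\Phi$. By \ref{F1} it extends to an operator $Q$ on $X_S$ with the same norm. Finally, $\Phi$ and $Q$ are $1$-Lipschitz and $Q\circ\Phi$ is the identity, so $\Phi$ preserves distances and $\norm{Q}=1$.
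\end{proof}

\begin{remark}
In terms of Lipschitz-free spaces, Theorem \ref{th:lifting} says that the barycentre map of $L_\infty(\mu_\cc)$ factors through $\ell_\infty$. A quotient map onto a separable space that has a Lipschitz right inverse also has a linear one \cite{GK}. We will see in Lemma \ref{lm:noinjection} that $Q:\ell_\infty\to L_\infty(\mu_\cc)$ does not.
\end{remark}

\section{Lipschitz classification}\label{sec:class}

To pass from liftings to Lipschitz isomorphisms, we combine the change of variables of Aharoni and Lindenstrauss \cite{AhL} with Pe\l czy\'nski's decomposition method.

\begin{lemma}\label{lm:decomposition}
Let $X,Y$ be Banach spaces and let $Q:X\to Y$ be a bounded operator with a Lipschitz right inverse. Then $X\sim\ker Q\oplus Y$. If moreover $X\simeq\ell_\infty(X)$ and $Y$ contains a complemented copy of $X$, then $X\sim Y$.
\end{lemma}

\begin{proof}
Let $N=\ker Q$ and let $\Phi$ be the right inverse. Subtracting $\Phi(0)\in N$, we may assume that $\Phi(0)=0$. The maps
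$$(u,y)\mapsto u+\Phi(y),\qquad x\mapsto\bigl(x-\Phi(Qx),Qx\bigr)$$
are mutually inverse Lipschitz maps between $N\oplus Y$ and $X$. They fix the origin, so applying them coordinatewise gives $\ell_\infty(X)\sim\ell_\infty(N\oplus Y)$. Under the additional hypotheses we get
$$X\sim\ell_\infty(N\oplus Y)\simeq\ell_\infty(N\oplus Y)\oplus Y\sim X\oplus Y .$$
Also $X\simeq X\oplus X$ and $Y\simeq X\oplus W$ for some $W$, so $X\oplus Y\simeq Y$.
\end{proof}

The linear obstruction goes back to Rosenthal \cite{Ros1}. We include the short argument.

\begin{lemma}\label{lm:noinjection}
If $\Gamma$ is uncountable, then there is no injective bounded operator from $L_\infty(\mu_\Gamma)$ into $\ell_\infty$.
\end{lemma}

\begin{proof}
Let $(\varphi_n)$ be a sequence in $L_\infty(\mu_\Gamma)^*$. By the Yosida--Hewitt decomposition \cite{YH}, there are $g_n\in L_1(\mu_\Gamma)$ and sets $E_n$ with $\mu_\Gamma(E_n)<2^{-n-1}$ such that $\varphi_n(f)=\int fg_n\,d\mu_\Gamma$ whenever $f$ vanishes on $E_n$. The complement $A$ of $\bigcup_nE_n$ has positive measure. Pick a coordinate $\gamma$ on which neither $A$ nor any $g_n$ depends. Then $\chi_Ar_\gamma$ is nonzero and is annihilated by every $\varphi_n$.
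\end{proof}

\begin{theorem}\label{th:main}
The spaces $\ell_\infty$ and $L_\infty(\mu_\cc)$ are Lipschitz isomorphic, but $L_\infty(\mu_\cc)$ is not linearly isomorphic to any subspace of $\ell_\infty$. In particular, $\ell_\infty$ is not determined by its Lipschitz structure.
\end{theorem}

\begin{proof}
Apply Theorem \ref{th:lifting} with $S=\{0,1\}$, so that $\abs{\Gamma}=\cc$ and $X_S=\ell_\infty$. We have $\ell_\infty\simeq\ell_\infty(\ell_\infty)$. A sequence of disjoint non-null sets provides a copy of $\ell_\infty$ in $L_\infty(\mu_\cc)$, and it is complemented because $\ell_\infty$ is injective. Now use Lemmas \ref{lm:decomposition} and \ref{lm:noinjection}.
\end{proof}

Allowing $S$ to be infinite leads to a complete classification, which should be compared with \ref{F2}.

\begin{theorem}\label{th:class}
Let $\mu$ and $\nu$ be $\sigma$-finite measures such that $L_\infty(\mu)$ and $L_\infty(\nu)$ are infinite-dimensional. The following are equivalent:
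\begin{enumerate}[label={\upshape{(\roman*)}}]
\item $L_\infty(\mu)$ and $L_\infty(\nu)$ are Lipschitz isomorphic,
\item $L_\infty(\mu)$ and $L_\infty(\nu)$ are homeomorphic,
\item $\dens L_\infty(\mu)=\dens L_\infty(\nu)$,
\item $(\dens L_1(\mu))^{\aleph_0}=(\dens L_1(\nu))^{\aleph_0}$.
\end{enumerate}
\end{theorem}

\begin{proof}
The implications (i)$\Rightarrow$(ii)$\Rightarrow$(iii) are trivial. Let $\kappa=\dens L_1(\mu)$, so that $L_\infty(\mu)\simeq L_\infty(\mu_\kappa)$ by \ref{F2}.

(iii)$\Rightarrow$(iv): It suffices to check that $\dens L_\infty(\mu_\kappa)=\kappa^{\aleph_0}$. Every element of this space is a Borel function of countably many coordinates, so there are at most $\kappa^{\aleph_0}$ elements. For the other inequality, fix a countably infinite set $\Gamma_0\subset\kappa$ with $\abs{\kappa\setminus\Gamma_0}=\kappa$, and disjoint non-null sets $A_n$, $n\in\NN$, that depend only on $\Gamma_0$. The functions $\sum_n\chi_{A_n}r_{\gamma_n}$, where $(\gamma_n)$ runs over all sequences in $\kappa\setminus\Gamma_0$, are at mutual distance $2$.

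(iv)$\Rightarrow$(i): Take $S$ of cardinality $\kappa$ and $\Gamma=S^\NN$. Both $X_S$ and $\ell_\infty(X_S)$ are $L_\infty$ spaces over $\sigma$-finite measures whose $L_1$ spaces have density $\kappa$. By \ref{F2}, both are isomorphic to $L_\infty(\mu_\kappa)$. The latter space is complemented in $L_\infty(\mu_\Gamma)$ by a conditional expectation. Theorem \ref{th:lifting} and Lemma \ref{lm:decomposition} now give
$$L_\infty(\mu)\simeq X_S\sim L_\infty(\mu_\Gamma),$$
and the last space depends only on $\abs{\Gamma}=\kappa^{\aleph_0}$. The same argument applies to $\nu$.
\end{proof}

Next we identify the dual spaces that are Lipschitz isomorphic to $\ell_\infty$. The additional ingredient is Kalton's observation \cite{Kalton11} that $\lipfree{\ell_\infty}$ embeds linearly into $\ell_\infty$, whose proof we recall below.

\begin{theorem}\label{th:injective}
Let $X$ be an infinite-dimensional Banach space that is complemented in its bidual. The following are equivalent:
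\begin{enumerate}[label={\upshape{(\roman*)}}]
\item $X$ is Lipschitz isomorphic to $\ell_\infty$,
\item $X$ is injective and Lipschitz isomorphic to a subset of $\ell_\infty$,
\item $X$ is injective and $\lipfree{X}$ is linearly isomorphic to a subspace of $\ell_\infty$.
\end{enumerate}
\end{theorem}

\begin{proof}
(i)$\Rightarrow$(ii): Let $h:X\to\ell_\infty$ be a Lipschitz isomorphism and let $W$ be a Banach space containing $X$. Applying McShane's theorem to each coordinate, extend $h$ to a Lipschitz map $\tilde h:W\to\ell_\infty$. Then $h^{-1}\circ\tilde h$ is a Lipschitz retraction onto $X$, and $X$ is complemented in $W$ by \ref{F4}.

(ii)$\Rightarrow$(iii): The space $\lipfree{X}$ is isomorphic to a subspace of $\lipfree{\ell_\infty}$. The coordinate projections $P_n:\ell_\infty\to\ell_\infty^n$ induce a norm one operator
$$\lipfree{\ell_\infty}\to\Bigl(\bigoplus_{n\in\NN}\lipfree{\ell_\infty^n}\Bigr)_{\ell_\infty}.$$
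On any fixed finite set the distortion of $P_n$ tends to $1$. So this operator preserves the norm of finitely supported elements, and it is therefore an isometry. Each $\lipfree{\ell_\infty^n}$ is separable and thus embeds isometrically into $\ell_\infty$. Hence so does their $\ell_\infty$-sum.

(iii)$\Rightarrow$(i): Let $J:\lipfree{X}\to\ell_\infty$ be an isomorphic embedding. By injectivity, $\beta\circ J^{-1}$ extends to an operator $Q:\ell_\infty\to X$, and $J\circ\delta$ is a Lipschitz right inverse of $Q$. By \ref{F3}, $X$ contains a copy of $\ell_\infty$, necessarily complemented. So Lemma \ref{lm:decomposition} applies.
\end{proof}

In particular, the linked families of Example \ref{ex:linked} suffice even in the absence of a measure.

\begin{corollary}
Let $K$ be an infinite, extremally disconnected compact space. Suppose that its nonempty clopen sets can be distributed into nonempty families $\mathcal L_n$, $n\in\NN$, such that any two members of the same family intersect. Then $C(K)$ is Lipschitz isomorphic to $\ell_\infty$.
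\end{corollary}

\begin{proof}
The functions $\xi_n(f)=\sup_{A\in\mathcal L_n}\min_Af$ are $1$-Lipschitz on $C(K)$. The hypothesis gives $\min_Af\leq\xi_n(f)\leq\max_Af$ for every $A\in\mathcal L_n$. Given $f,g\in C(K)$, apply this to small clopen neighbourhoods of a point where $\abs{f-g}$ attains its maximum. It follows that $(\xi_n):C(K)\to\ell_\infty$ preserves distances. Now use \ref{F1} and Theorem \ref{th:injective}.
\end{proof}

The hypothesis on the bidual cannot be removed from Theorem \ref{th:injective}. This has consequences for a large class of spaces.

\begin{corollary}\label{cor:dual}
There is a closed subspace of $\ell_\infty$ that is Lipschitz isomorphic to $\ell_\infty$ and is not complemented in its bidual. Moreover, every dual Banach space containing $c_0$ is Lipschitz isomorphic to a Banach space that is not complemented in its bidual. In particular, $\Lip(M)$ is not determined by its Lipschitz structure for any infinite metric space $M$.
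\end{corollary}

\begin{proof}
Let $N$ be the kernel of the operator $Q:\ell_\infty\to L_\infty(\mu_\cc)$ from Theorem \ref{th:lifting}. A complement of $N$ would be isomorphic to $L_\infty(\mu_\cc)$, so $N$ is not complemented in $\ell_\infty$ by Lemma \ref{lm:noinjection}. However, $x\mapsto x-\Phi(Qx)$ is a Lipschitz retraction onto $N$. By \ref{F4}, $N$ is not complemented in its bidual, and then the same is true of any space containing a complemented copy of $N$. By Theorem \ref{th:main} and Lemma \ref{lm:decomposition},
$$N\oplus\ell_\infty\sim N\oplus L_\infty(\mu_\cc)\sim\ell_\infty ,$$
which proves the first statement.

A dual space $X$ containing $c_0$ contains $\ell_\infty$, by the Bessaga--Pe\l czy\'nski theorem. Thus $X\simeq X\oplus\ell_\infty\sim X\oplus\ell_\infty\oplus N$. For the last statement, recall that dual spaces are complemented in their biduals, and that $\Lip(M)$ contains $\ell_\infty$ when $M$ is infinite \cite{CDW}.
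\end{proof}

\section{Remarks and open questions}\label{sec:remarks}

Theorem \ref{th:main} allows us to study the Lipschitz geometry of $\ell_\infty$ in a space with uncountably many independent coordinates. We illustrate this with nonlinear quotients. A Lipschitz map $f:X\to Z$ is a \emph{Lipschitz quotient map} if there is $c>0$ such that $f(B(x,t))\supset B(f(x),ct)$ for all $x\in X$ and $t>0$, where $B(x,t)$ denotes the closed ball \cite{BJLPS}. Every separable linear quotient of $\ell_\infty$ is reflexive, which raises the question of whether $c_0$ is a Lipschitz quotient of $\ell_\infty$; see \cite[Chapter 11]{BL}.

Johnson, Lindenstrauss, Preiss and Schechtman \cite{JLPS} showed that a \emph{separable} space containing $\ell_1$ has every separable Banach space as a Lipschitz quotient. We borrow their idea of passing through a metric tree.

\begin{theorem}\label{th:quotient}
A Banach space $Z$ is a Lipschitz quotient of $\ell_\infty$ if and only if $\dens Z\leq\cc$. In particular, $c_0$ is a Lipschitz quotient of $\ell_\infty$.
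\end{theorem}

\begin{proof}
Necessity is clear, as $\abs{\ell_\infty}=\cc$. Suppose that $\dens Z\leq\cc$, so that $\abs{Z}\leq\cc$. Let $T$ be the set of all $1$-Lipschitz paths $u:[0,a_u]\to Z$ with $a_u\geq0$ and $u(0)=0$. Equip it with the metric
$$d(u,v)=a_u+a_v-2\max\{t\leq\min(a_u,a_v):u=v\text{ on }[0,t]\}.$$
Then $T$ is an $\RR$-tree and $\abs{T}\leq\cc^{\aleph_0}=\cc$. It is also complete. Indeed, along a Cauchy sequence the numbers $a_u$ converge to some $a$ and the paths eventually agree on $[0,t]$ for each $t<a$; the resulting path extends continuously to $[0,a]$ and is the limit. Complete $\RR$-trees are hyperconvex \cite{Kirk}, which means that $1$-Lipschitz maps into $T$ have $1$-Lipschitz extensions to arbitrary larger domains.

The map $u\mapsto u(a_u)$ is $1$-Lipschitz. It sends $B(u,t)$ onto $B(u(a_u),t)$, since any path can be prolonged by a segment. By Theorem \ref{th:main}, it is thus enough to find a Lipschitz quotient map from $L_\infty(\mu_\Gamma)$ onto $T$, where $\abs{\Gamma}=\cc$.

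Split $\Gamma$ into sets $\Gamma_\alpha$, $\alpha<\omega_1$, of cardinality $\cc$. Let $Y_\alpha$ consist of the functions in $L_\infty(\mu_\Gamma)$ that depend only on $\bigcup_{\alpha'<\alpha}\Gamma_{\alpha'}$. Then $\abs{Y_\alpha}=\cc$ and $L_\infty(\mu_\Gamma)=\bigcup_{\alpha<\omega_1}Y_\alpha$. We define a $1$-Lipschitz map $f$ into $T$ by transfinite recursion.

At the beginning of step $\alpha$, $f$ is defined on a subset of $Y_\alpha$, and we extend it to $Y_\alpha$ by hyperconvexity. Then we assign distinct coordinates $\gamma(y,u)\in\Gamma_\alpha$ to the pairs $(y,u)\in Y_\alpha\times T$ and set
\begin{equation}\label{eq:lift}
f\bigl(y+d(f(y),u)\,r_{\gamma(y,u)}\bigr)=u .
\end{equation}
For $y,y'\in Y_\alpha$, distinct $\gamma,\gamma'\in\Gamma_\alpha$ and $t,t'\geq0$, independence gives
$$\norm{(y+tr_\gamma)-(y'+t'r_{\gamma'})}=t+\norm{y-y'}+t' .$$
By the triangle inequality in $T$, \eqref{eq:lift} is therefore a well defined $1$-Lipschitz extension of $f$ to a subset of $Y_{\alpha+1}$. This completes the recursion. By \eqref{eq:lift}, the final map sends $B(y,t)$ onto $B(f(y),t)$ for all $y$ and $t$.
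\end{proof}

Our second application concerns subsets of $\ell_\infty$. Kalton \cite{Kalton11} proved that $\ell_\infty/c_0$ has no bi-Lipschitz embedding into $\ell_\infty$, while every space of density at most $\cc$ with an unconditional basis has one. The case of reflexive spaces was left open; see also \cite{GLZ}. It yields to the device used in Lemma \ref{lm:concentration}: we separate finitely many indices by one of countably many partitions, chosen so that all other indices have a negligible effect.

\begin{theorem}\label{th:wcg}
Let $X$ be a weakly compactly generated Banach space with $\dens X\leq\cc$. There is a map $h:X\to\ell_\infty$ such that
$$\tfrac13\norm{x-y}\leq\norm{h(x)-h(y)}\leq\norm{x-y}\qquad\text{for all }x,y\in X.$$
\end{theorem}

\begin{proof}
By the Amir--Lindenstrauss theorem (see \cite[Chapter 13]{FHHMZ}), there is a linearly dense family $(e_\gamma)_{\gamma\in\Gamma}$ in $X$ such that $(\varphi(e_\gamma))_\gamma\in c_0(\Gamma)$ for every $\varphi\in X^*$. We may assume that $\Gamma\subset\RR$.

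A \emph{pattern} $P$ consists of a number $k\in\NN$, rationals $a_1,\ldots,a_k$, disjoint open intervals $I_1,\ldots,I_k$ with rational endpoints, and a rational $q_E$ for each $E\subset\{1,\ldots,k\}$. Put
$$
D_P=\Bigl\{\sum_{i=1}^ka_ie_{\gamma_i}:\ \gamma_i\in\Gamma\cap I_i,\ \ \Bigl\|\sum_{i\in E}a_ie_{\gamma_i}\Bigr\|\geq q_E\text{ for all }E\Bigr\}.
$$
There are countably many patterns. The functions $\dist(\cdot,D_P)-\dist(0,D_P)$, for $D_P\neq\emptyset$, are the coordinates of a $1$-Lipschitz map $h:X\to\ell_\infty$.

By density, it suffices to prove the lower estimate when $x=\sum_{i=1}^ka_ie_{\gamma_i}$ with rational $a_i$ and distinct $\gamma_i$. Fix $y\in X$ and $\varepsilon>0$. For each $E$ let $x_E=\sum_{i\in E}a_ie_{\gamma_i}$, choose a rational $q_E\in[\norm{x_E}-\varepsilon,\norm{x_E}]$, and choose $\varphi_E\in X^*$ with $\norm{\varphi_E}\leq1$ and
$$\varphi_E(x-x_E-y)=\norm{x-x_E-y}.$$
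Since $(\varphi_E(e_\gamma))_\gamma\in c_0(\Gamma)$, we can take the intervals $I_i\ni\gamma_i$ so small that $\abs{a_i\varphi_E(e_\gamma)}\leq\varepsilon/k$ for all $E$ and all $\gamma\in\Gamma\cap I_i$ other than $\gamma_i$. This defines a pattern $P$ with $x\in D_P$.

Let $x'=\sum_ia_ie_{\gamma_i'}$ be any element of $D_P$, written as in the definition of that set. Put $E=\{i:\gamma_i'\neq\gamma_i\}$, $x_E'=\sum_{i\in E}a_ie_{\gamma_i'}$ and $t=\norm{x-x_E-y}$. Then
$$x'-y=(x-x_E-y)+x_E' .$$
Applying $\varphi_E$ gives $t\leq\norm{x'-y}+\varepsilon$. We also have $\norm{x_E}-\varepsilon\leq\norm{x_E'}\leq\norm{x'-y}+t$. Hence
$$\norm{x-y}\leq t+\norm{x_E}\leq 3\norm{x'-y}+3\varepsilon .$$
So $\dist(y,D_P)\geq\frac13\norm{x-y}-\varepsilon$, whereas $\dist(x,D_P)=0$.
\end{proof}

We close with two problems that our methods leave open. Theorem \ref{th:injective} only describes those spaces Lipschitz isomorphic to $\ell_\infty$ that are complemented in their biduals. In view of Corollary \ref{cor:dual} and Theorem \ref{th:quotient}, the following is a natural test case for a general description.

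\begin{question}
Is $\ell_\infty\oplus c_0$ Lipschitz isomorphic to $\ell_\infty$?
\end{question}

The second problem concerns the assumption of $\sigma$-finiteness in Theorem \ref{th:class}.

\begin{question}
Which cardinal invariants classify the spaces $L_1(\mu)^*$, for arbitrary measures $\mu$, up to Lipschitz isomorphism?
\end{question}

\end{document}
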